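\documentclass[fleqn,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\newcommand{\Pp}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\begin{document}

\begin{center}
{\LARGE\textbf{Comparison inequalities from finitely many moments}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent\textbf{Abstract:} We compare the maximum of an arbitrary random vector $X$ in $\R^m$ with that of a Gaussian vector $G$, assuming only that $\E[p(X)^2]\le\Lambda\,\E[p(G)^2]$ for the polynomials $p$ of degree at most $k$. We obtain two-sided inequalities of Slepian and Sudakov--Fernique type, with no condition of independence, smoothness or nondegeneracy. If the moments agree up to order $k$, then the probabilities of all rectangles agree within $C\log^{3/2}(mk)/\sqrt k$. For unit variances, the expected maxima agree within $o(\sqrt{\log m})$ as soon as $k/\log m\to\infty$, and this threshold is sharp. The same method shows that $O(\delta^{-2}\log^4(m/\delta))$-wise independent bits fall in any polytope with $m$ facets with the correct probability, up to $\delta$. The earlier bounds known to us are polynomial in $m$. Finally, the Parisi formula for the Sherrington--Kirkpatrick model with $N$ spins is shown to hold whenever any $k_N$ of the couplings are independent and $k_N/N\to\infty$.}

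\section{Introduction}

The law of a centered Gaussian vector $G=(G_1,\dots,G_m)$ is encoded in the quadratic form $p\mapsto\E[p(G)^2]$ on linear functions. The inequalities of Slepian and of Sudakov and Fernique turn comparisons between two such forms into comparisons between maxima. For a vector $X$ which is not Gaussian, this form says very little about $\max_tX_t$. We show in this article that the comparison is restored, for completely arbitrary $X$, when linear functions are replaced by polynomials whose degree is a large multiple of $\log m$. Here is the notion that we use.

\begin{defi}\label{def}
We consider two kinds of reference spaces $(\Omega,\mu)$.
\begin{itemize}
\item[(G)] $\mu$ is a centered Gaussian measure on $\Omega=\R^n$, and $\cP_k$ is the space of polynomials of degree at most $k$.
\item[(P)] $\mu$ is a product probability measure on $\Omega=\Omega_1\times\dots\times\Omega_n$, and $\cP_k$ is the linear span of the bounded measurable functions of at most $k$ coordinates.
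\end{itemize}
Let $\Lambda\ge1$. A probability measure $\nu$ on $\Omega$ is \emph{$(k,\Lambda)$-dominated} by $\mu$ if
\begin{equation}\label{dom}
\int p^2\,d\nu\le\Lambda\int p^2\,d\mu\qquad\text{for all }p\in\cP_k .
\end{equation}
We use the same term for random vectors with laws $\nu$ and $\mu$.
\end{defi}

\begin{rem}\label{remdef}
(i) Condition \eqref{dom} holds with $\Lambda=1$ if the moments of order at most $2k$ agree in case (G), or if all $2k$-dimensional marginals agree in case (P). In case (G) it is preserved by linear maps. One-sided conditions of this kind also occur in robust learning \cite{GSSV}.

(ii) The measure $\nu$ may be very far from $\mu$. For instance, $k$-wise independent uniform signs $x_1,\dots,x_n$ can be produced from $O(k\log n)$ random bits \cite{ABI}.
\end{rem}

Comparison results for non-Gaussian vectors usually rest on a structural property of the whole law. Nourdin, Peccati and Viens \cite{NPV} treat Malliavin differentiable vectors on Wiener space, replacing the covariance by a random operator $\Gamma$. They also ask, in effect, how far the Sherrington--Kirkpatrick universality class extends among dependent media. The Gaussian approximation theory that starts with \cite{CCK} concerns sums of independent vectors; see \cite{CCKK} for its present state. Subgaussian tails alone give an upper bound on the expected maximum with the loss of a constant factor \cite{vH}. For the classical method of moments, the following is the basic estimate.

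\begin{prop}\label{easy}
Let $X$ be $(k,\Lambda)$-dominated by a centered Gaussian vector $G$ in $\R^m$ with $\E[G_t^2]\le\sigma^2$ for all $t$. Then $\E[\max_tX_t^2]\le2k\sigma^2(m\Lambda)^{1/k}$.
\end{prop}

Indeed, the $k$-th power of the left side is at most $\sum_t\E[X_t^{2k}]\le m\Lambda(2k\sigma^2)^k$. This union bound ignores the correlations of $G$ and gives no lower bound. For the Sherrington--Kirkpatrick model it does not give the correct constant.

The question of which probabilities are determined by low-order moments has mostly been studied in complexity theory. Bazzi \cite{Bazzi} proved that $O(\log^2(m/\delta))$-wise independence determines within $\delta$ the probability of a conjunction of $m$ Boolean clauses; see also \cite{Raz,Bra}. For one half-space, about $\delta^{-2}$-wise independence is enough \cite{DGJSV}. For an intersection of $m$ half-spaces, on the cube or in Gauss space, the bounds that we know require $k$ to be a power of $m$ \cite{DKN,GOWZ,KSV}. A polylogarithmic dependence on $m$ has been reached for specially designed pseudorandom generators \cite{HKM,CDS,OST}, whose analysis uses their construction.

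We prove that polylogarithmic $k$ suffices for \emph{every} distribution, both in Gauss space (Corollary \ref{rect}) and on the cube (Theorem \ref{cube}). For expected maxima and free energies we find the exact threshold, $k\gg\log m$ (Theorem \ref{sf} and Proposition \ref{sharp}). We do not claim that the powers of the logarithm in Corollary \ref{rect} and Theorem \ref{cube} are optimal.

Our proofs use neither interpolation nor integration by parts under $\nu$. They rest on the inequality
\begin{equation}\label{basic}
\1_A\le(1-p)^2+2|p|\,\1_A ,
\end{equation}
valid for every event $A$ and every function $p$. We take from Bazzi \cite{Bazzi} and Razborov \cite{Raz} the idea of using an $L^2(\mu)$ approximation $p$ whose error is small enough to survive a sum over all $m$ constraints, and of splitting a union according to the first constraint that fails. The indicator of a polytope has no such approximation of low degree. The new point is that the conditional probability of the polytope, as seen through a slightly noisy observation, does have one. The margin created by the noise can then be exploited one constraint at a time.

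Section \ref{S2} contains the inequality of Slepian type and the general principle behind it. In Section \ref{S3} we deduce an inequality of Sudakov--Fernique type and show that its threshold is sharp. Section \ref{S4} deals with product measures and polytopes in the cube, and Section \ref{S5} with the Sherrington--Kirkpatrick model. Throughout, $m\ge2$, the letters $C,c$ denote positive absolute constants which may change from line to line, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mu)$.

\section{A result of Slepian type}\label{S2}

\begin{thm}\label{slep}
There is an absolute constant $C$ with the following property. Let $G$ be a centered Gaussian vector in $\R^m$ with $\E[G_t^2]\le\sigma^2$ for all $t$, where $\sigma>0$, and let $X$ be $(k,\Lambda)$-dominated by $G$. Let $1\le\ell\le k/C$ and $\eta=C\sigma\ell/\sqrt k$. Then, for every $a\in\R^m$,
\begin{align}
\Pp\big[\max_t(X_t-a_t)>\eta\big]&\le\Lambda\Big(\Pp\big[\max_t(G_t-a_t)>0\big]+Cme^{-\ell}\Big),\label{s1}\\
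\Pp\big[\max_t(X_t-a_t)\le-\eta\big]&\le\Lambda\Big(\Pp\big[\max_t(G_t-a_t)\le0\big]+Cme^{-\ell}\Big).\label{s2}
\end{align}
\end{thm}

\begin{rem}
If $X$ had a density bounded by $\Lambda$ with respect to $G$, both inequalities would be obvious, with no shift and no remainder. The theorem says that, as far as maxima are concerned, it is enough to test such a bound on squares of low-degree polynomials. The covariance of $G$ is arbitrary and may be singular.
\end{rem}

\begin{cor}\label{rect}
Let $G$ be a centered Gaussian vector in $\R^m$ with positive variances, and let $X$ have the same joint moments as $G$ up to order $k\ge2$. Then, for every product $R$ of closed intervals,
\[
\big|\Pp[X\in R]-\Pp[G\in R]\big|\le C\,\frac{\sqrt{\log m}\,\log(mk)}{\sqrt k}.
\]
In particular, the same bound holds for every polytope with $m$ facets in $\R^n$, whatever $n$, when a random vector has the moments of the standard Gaussian vector up to order $k$.
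\end{cor}

\noindent\textit{Proof.} Rescale the coordinates to have unit variance. Replacing $X,G$ by $(X,-X),(G,-G)$, we may assume that $R=\{x\le a\}$. Put $\ell=\log(mk)$. We may assume that $k\ge C\ell$ with $C$ large, as the claim is trivial otherwise. Apply Theorem \ref{slep} with $(\lfloor k/2\rfloor,1)$ in place of $(k,\Lambda)$, using \eqref{s1} at $a-\eta\1$ and \eqref{s2} at $a+\eta\1$. Conclude by Nazarov's inequality \cite{Naz}, which states that $\Pp[G\le b+\eta\1]-\Pp[G\le b]\le\eta(\sqrt{2\log m}+2)$ for all $b$ when the variances equal one.\qed

\medskip

We deduce Theorem \ref{slep} from a principle which covers both cases of Definition \ref{def}. In case (G) we now take $\mu$ to be the standard Gaussian measure, and we call $Y(x)=v\cdot x$ a \emph{normalized sum} if $|v|\le1$. In case (P), a normalized sum is a function $Y(x)=\sum_if_i(x_i)$ in which the $f_i$ are centered under $\mu$ and $\sum_i\sup|f_i|^2\le1$. We put $j=\lfloor k/2\rfloor$ and write $\Pi$ for the orthogonal projection of $L^2(\mu)$ onto degree at most $j$. It maps bounded functions into $\cP_j$.

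\begin{prop}\label{main}
There is an absolute constant $C_0$ with the following property. Let $\ell\ge1$, $\eps=e^{-\ell}$, $k\ge C_0\ell$ and $\eta\ge C_0\ell/\sqrt k$. For $t\le m$, let $H_t=h_t+Y_t$, where $Y_t$ is a normalized sum and $h_t$ is a constant or, in case (P), a function of at most $k/4$ coordinates taking finitely many values. Assume that there are functions $\widehat H_t(x,\omega)$, depending on an auxiliary random variable $\omega$, such that:
\begin{itemize}
\item[(A)] $\Pp_\omega[\,|\widehat H_t(x,\omega)-H_t(x)|>\eta\,]\le\eps$ for all $x$ and $t$;
\item[(B)] for every $b\in(-\infty,\infty]^m$, the function $u(x)=\Pp_\omega[\widehat H_t(x,\omega)\le b_t\text{ for all }t]$ satisfies $\|u-\Pi u\|\le\eps$.
\end{itemize}
If $\nu$ is $(k,\Lambda)$-dominated by $\mu$, then $M=\max_tH_t$ satisfies
\begin{equation}\label{concl}
\nu(M>4\eta)\le\Lambda\big(\mu(M>0)+Cm\eps\big),\qquad
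\nu(M\le-4\eta)\le\Lambda\big(\mu(M\le0)+Cm\eps\big).
\end{equation}
\end{prop}

\noindent\textit{Proof of Theorem \ref{slep}.} Assume $\sigma=1$. Write $G=VZ$, where $V$ has full column rank and $Z$ is standard Gaussian in $\R^n$. If $y$ is orthogonal to the range of $V$, then \eqref{dom} gives $y\cdot X=0$ a.s. Hence $X=V\xi$, where $\xi$ is $(k,\Lambda)$-dominated by $Z$. Let $v_t$ be the rows of $V$, and put
\[
H_t(x)=v_t\cdot x-a_t,\qquad\widehat H_t(x,\omega)=H_t(x+\sqrt s\,\omega),\qquad s=8\ell/k\le1,
\]
where $\omega$ is standard Gaussian. With $\eta_0=C_0\ell/\sqrt k$ and $C_0$ large, (A) holds for $\eta_0$ because $2e^{-\eta_0^2/(2s)}\le e^{-\ell}$.

Let $\rho=(1+s)^{-1/2}$. Since $\rho(x+\sqrt s\,\omega)=\rho x+\sqrt{1-\rho^2}\,\omega$, Mehler's formula shows that the function $u$ in (B) is the image of an indicator under the Ornstein--Uhlenbeck operator which multiplies the $i$-th Wiener chaos by $\rho^i$. Therefore
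\[
\|u-\Pi u\|\le\rho^{j+1}\le(1+s)^{-k/4}\le e^{-sk/8}=\eps .
\]
Proposition \ref{main} now gives the result.\qed

\medskip
\noindent\textit{Proof of Proposition \ref{main}.}

\smallskip
\noindent\emph{Step 1: multiplication by a normalized sum.} Put $L=4\sqrt{k+1}$. We claim that every normalized sum $Y$ satisfies
\begin{equation}\label{mult}
\|YP\|\le\tfrac12L\,\|P\|\qquad\text{for all }P\in\cP_k .
\end{equation}
In case (G), write $YP=\partial_vP+(YP-\partial_vP)$. We have $\|\partial_vP\|^2\le k\|P\|^2$, and Gaussian integration by parts gives $\|YP-\partial_vP\|^2=|v|^2\|P\|^2+\|\partial_vP\|^2$. This proves \eqref{mult}.

In case (P), let $E_i$ denote integration in $x_i$, let $D_i=I-E_i$, and put $Q=YP\in\cP_{k+1}$. Since $f_i$ is centered,
\[
\langle f_iP,Q\rangle=\langle f_iD_iP,Q\rangle+\langle f_iE_iP,D_iQ\rangle .
\]
The Hoeffding decomposition gives $\sum_i\|D_iP\|^2\le k\|P\|^2$ and $\sum_i\|D_iQ\|^2\le(k+1)\|Q\|^2$. Summing over $i$ and using the Cauchy--Schwarz inequality, we get $\|Q\|^2\le2\sqrt{k+1}\,\|P\|\|Q\|$, which is \eqref{mult}.

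We record two consequences. First, $\int_{|Y|>L}P^2d\mu\le\|P\|^2/4$, so that
\begin{equation}\label{loc1}
\|P\|^2\le\frac43\int_{|Y|\le L}P^2\,d\mu\qquad\text{for }P\in\cP_k .
\end{equation}
Second, for $p\in\cP_j$ we have $Y^jp\in\cP_k$. By \eqref{dom} and $j$ applications of \eqref{mult},
\begin{equation}\label{loc2}
\int_{|Y|>L}p^2\,d\nu\le\Lambda L^{-2j}\|Y^jp\|^2\le\Lambda4^{-j}\|p\|^2\le\Lambda\eps^2\|p\|^2 .
\end{equation}

\smallskip
\noindent\emph{Step 2: a polynomial step function.} For every $b\in\R$ there is a polynomial $q_b$ of degree at most $k/4$ such that, on $[-L,L]$,
\begin{equation}\label{step}
0\le q_b\le1,\qquad q_b(y)\le\eps\ \text{ if }y\le b,\qquad q_b(y)\ge\tfrac12\ \text{ if }y\ge b+\eta .
\end{equation}
We use the amplification device of \cite{DGJSV}. Consider the function equal to $1/8$ to the left of $b$, equal to $7/8$ to the right of $b+\eta$, and affine in between. By Jackson's theorem it is within $1/8$, on $[-L,L]$, of a polynomial $r$ of degree at most $C(1+L/\eta)$. With $i=\lceil8\ell\rceil$, set $q_b(y)=\Pp[\mathrm{Bin}(i,r(y))>i/2]$, which is a polynomial in $r(y)$ of degree at most $i$. Hoeffding's inequality gives \eqref{step}. The degree of $q_b$ is at most $C\ell(1+L/\eta)\le Ck/C_0$, which is at most $k/4$ when $C_0$ is large.

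\smallskip
\noindent\emph{Step 3: one constraint.} Let $H=h+Y$ be one of the functions $\pm H_t$. We claim that
\begin{equation}\label{one}
\int_{H>3\eta}p^2\,d\nu\le7\Lambda\Big(\int_{H>2\eta}p^2\,d\mu+\eps^2\|p\|^2\Big)\qquad\text{for }p\in\cP_j .
\end{equation}
Put $W=\sum_z\1_{\{h=z\}}\,q_{2\eta-z}(Y)$, where $z$ runs over the values of $h$. Then $W\in\cP_j$, so $Wp\in\cP_k$. By \eqref{step}, \eqref{dom} and \eqref{loc1},
\begin{align*}
\int_{H>3\eta,\ |Y|\le L}p^2\,d\nu&\le4\int(Wp)^2\,d\nu\le\frac{16}3\Lambda\int_{|Y|\le L}W^2p^2\,d\mu\\
&\le\frac{16}3\Lambda\Big(\int_{H>2\eta}p^2\,d\mu+\eps^2\|p\|^2\Big).
\end{align*}
Adding \eqref{loc2} proves \eqref{one}.

Suppose now that $0\le u\le1$, that $\|u-\Pi u\|\le2\eps$, and that $u\le\eps$ on $\{H>2\eta\}$. Then $\|\Pi u\|\le1$ and $\int_{H>2\eta}(\Pi u)^2d\mu\le9\eps^2$. By \eqref{one} and the Cauchy--Schwarz inequality,
\begin{equation}\label{small}
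\int_{H>3\eta}|\Pi u|\,d\nu\le9\sqrt\Lambda\,\eps .
\end{equation}

\smallskip
\noindent\emph{Step 4: conclusion.} For any $u$ with values in $[0,1]$, we have
\[
\int(1-\Pi u)^2d\nu\le\Lambda\|\Pi(1-u)\|^2\le\Lambda\int(1-u)\,d\mu .
\]
Together with \eqref{basic}, this gives, for every event $A$,
\begin{equation}\label{key}
\nu(A)\le\Lambda\int(1-u)\,d\mu+2\int_A|\Pi u|\,d\nu .
\end{equation}

For the first inequality in \eqref{concl}, take $A=\{M>3\eta\}$ and $u=\Pp_\omega[\max_t\widehat H_t\le\eta]$. By (A), $u\ge1-m\eps$ on $\{M\le0\}$, so $\int(1-u)d\mu\le\mu(M>0)+m\eps$. Again by (A), $u\le\eps$ on each set $\{H_t>2\eta\}$. By (B), estimate \eqref{small} applies to every $H_t$. Since $A$ is the union of the sets $\{H_t>3\eta\}$, the last term in \eqref{key} is at most $18m\sqrt\Lambda\,\eps$.

For the second inequality, take $A=\{M<-3\eta\}$ and
\[
u_t=\Pp_\omega\big[\widehat H_t>-\eta,\ \widehat H_i\le-\eta\text{ for all }i<t\big],\qquad
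u=\sum_tu_t=\Pp_\omega\big[\max_t\widehat H_t>-\eta\big].
\]
By (A), $u\ge1-\eps$ on $\{M>0\}$, so $\int(1-u)d\mu\le\mu(M\le0)+\eps$. Each $u_t$ is a difference of two functions as in (B), and $u_t\le\eps$ on $\{-H_t>2\eta\}$. Since $A$ is contained in every set $\{-H_t>3\eta\}$, estimate \eqref{small} gives
\[
\int_A|\Pi u|\,d\nu\le\sum_t\int_{-H_t>3\eta}|\Pi u_t|\,d\nu\le9m\sqrt\Lambda\,\eps .
\]
We conclude by \eqref{key}.\qed

\section{A result of Sudakov--Fernique type}\label{S3}

The previous section compares tails. We now integrate them.

\begin{thm}\label{sf}
Let $X$, $G$ and $\sigma$ be as in Theorem \ref{slep}, and assume that $k\ge C\log(m\Lambda)$ for a sufficiently large absolute constant $C$. Then, for every $h\in\R^m$,
\begin{equation}\label{sfeq}
\Big|\E\big[\max_t(X_t+h_t)\big]-\E\big[\max_t(G_t+h_t)\big]\Big|\le C\sigma\Big(\sqrt{\log\Lambda}+\frac{\log(mk)}{\sqrt k}\Big).
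\end{equation}
\end{thm}

\begin{rem}
The right side is $o(\sigma\sqrt{\log m})$ when $k/\log m\to\infty$ and $\Lambda=m^{o(1)}$. If $\E[\max_tG_t]$ is of order $\sigma\sqrt{\log m}$, as in mean-field spin glasses, the two expected maxima are then asymptotically equal.
\end{rem}

\begin{cor}\label{free}
The right side of \eqref{sfeq} also bounds $\big|\E\log\sum_te^{X_t}-\E\log\sum_te^{G_t}\big|$.
\end{cor}

\noindent\textit{Proof.} Let $g_1,\dots,g_m$ be independent standard Gumbel variables. For each $x\in\R^m$, a direct computation of the distribution function shows that
\begin{equation}\label{gumbel}
\max_t(x_t+g_t)-\log\sum_te^{x_t}\quad\text{is a standard Gumbel variable.}
\end{equation}
Apply \eqref{sfeq} with $h=g$, and average over $g$.\qed

\medskip
\noindent\textit{Proof of Theorem \ref{sf}.} We may assume $\sigma=1$ and $\max_th_t=0$. Put $U=\max_t(X_t+h_t)$ and $V=\max_t(G_t+h_t)$. Let $V^*$ be a variable with $\Pp[V^*>a]=\min(1,\Lambda\Pp[V>a])$ for all $a$. Its law is at most $\Lambda$ times the law of $V$. Gaussian concentration gives $\E e^{\lambda(V^*-\E V)}\le\Lambda e^{\lambda^2/2}$ for $\lambda>0$, and so
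\[
\E V^*\le\E V+\sqrt{2\log\Lambda}.
\]
Since $|U|\le\max_t|X_t|$ and $|V|\le\max_t|G_t|$, Proposition \ref{easy} and its proof show that $\E[U^2]$ and $\E[(V^*)^2]$ are at most $Ck$.

Apply \eqref{s1} with $\ell=\log(m\Lambda k^2)$, which is allowed by the assumption on $k$. We obtain
\[
\Pp[U>a+\eta]\le\Pp[V^*>a]+Ck^{-2}\qquad\text{for all }a .
\]
Integrate this over $|a|\le k^{3/2}$. Truncating $U$ or $V^*$ at $\pm k^{3/2}$ changes its mean by at most $Ck/k^{3/2}$. Hence $\E U\le\E V^*+\eta+Ck^{-1/2}$. As $\log\Lambda\le k$, the number $\eta=C\ell/\sqrt k$ is bounded by the right side of \eqref{sfeq}. This proves the upper bound on $\E U$. The lower bound follows in the same way from \eqref{s2}, with $-U$ and $-V$ in place of $U$ and $V$.\qed

\subsection{Example: the threshold is sharp}

No fixed multiple of $\log m$ moments is enough.

\begin{prop}\label{sharp}
For every $K\ge1$ there is $c_K>0$ such that, for infinitely many $m$, there exist a centered Gaussian vector $G$ in $\R^m$ with unit variances and a vector $X$ with the same moments up to order $K\log m$, for which
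\[
\E[\max_tX_t]\ge\E[\max_tG_t]+c_K\sqrt{\log m}.
\]
\end{prop}

\noindent\textit{Proof.} Choose an integer $A\ge4$ such that $A\ge2K\log b$, where $b=e(A+1)$. Let $Z$ be standard Gaussian in $\R^d$ and let $m=\lceil b^d\rceil$, so that $K\log m\le Ad$. By Tchakaloff's theorem \cite{BT}, there is a vector $\xi$ with at most $\binom{Ad+d}{d}\le m$ atoms which has the moments of $Z$ up to order $Ad$. Choose unit vectors $v_1,\dots,v_m$ which include the directions of all nonzero atoms, and put $X_t=v_t\cdot\xi$ and $G_t=v_t\cdot Z$. Then $\max_tX_t=|\xi|$, and H\"older's inequality gives
\[
\E|\xi|\ge\frac{(\E|\xi|^2)^{3/2}}{(\E|\xi|^4)^{1/2}}=\frac d{\sqrt{d+2}}.
\]
Let $\tau=1/(2b)$. A spherical cap $\{y:v_t\cdot y\ge\sqrt{1-\tau^2}\}$ has normalized measure at most $C\sqrt d\,\tau^{d-2}$, so the union of our $m$ caps has measure $o(1)$ as $d\to\infty$. Since $|Z|$ is independent of $Z/|Z|$, it follows that $\E[\max_tG_t]\le(\sqrt{1-\tau^2}+o(1))\sqrt d$.\qed

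\section{A result of Bazzi type}\label{S4}

We turn to product measures. On the cube, a linear form may be dominated by a few coordinates, and then it is not close to Gaussian. Nevertheless the analogue of Corollary \ref{rect} holds for all polytopes.

\begin{thm}\label{cube}
Let $\mu$ be the uniform measure on $\{-1,1\}^n$, and let $\nu$ be a probability measure whose $k$-dimensional marginals are uniform, with $k\ge2$. For every intersection $\mathcal K$ of $m$ half-spaces,
\[
|\nu(\mathcal K)-\mu(\mathcal K)|\le C\,\frac{\sqrt{\log m}\,\log^{3/2}(mk)}{\sqrt k}.
\]
\end{thm}

\begin{rem}
The error is at most $\delta\in(0,1)$ for $k=O(\delta^{-2}\log^4(m/\delta))$. The power of $\delta$ is optimal, already for one half-space \cite{DGJSV}. By Remark \ref{remdef}(ii), the theorem yields a pseudorandom generator for polytopes with seed length $O(\delta^{-2}\log^4(m/\delta)\log n)$. By linear programming duality \cite{Bazzi}, it also yields polynomials $p_-\le\1_{\mathcal K}\le p_+$ of degree $k$ on the cube with $\int(p_+-p_-)\,d\mu\le2\delta$. Such polynomials are the input of the testable learning method of \cite{GKK}.
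\end{rem}

We first verify the hypotheses of Proposition \ref{main}. The noise now consists in erasing a few coordinates. Part (a) below will be used in Section \ref{S5}.

\begin{prop}\label{prod}
In case (P), let $H_t=h_t+\sum_if_{ti}(x_i)$ for $t\le m$, where the sums are normalized and $|f_{ti}|\le\theta$. Let $\nu$ be $(k,\Lambda)$-dominated by $\mu$, and let $\ell\ge\max(1,\log m)$ and $\eps=e^{-\ell}$. Then \eqref{concl} holds in each of the following situations, for a sufficiently large absolute constant $C$.
\begin{itemize}
\item[(a)] The $h_t$ are constants, $k\ge C\ell$, and $\eta=C(\theta\ell+\ell/\sqrt k)$.
\item[(b)] The measure $\mu$ is uniform on $\{-1,1\}^n$, each $h_t$ depends on a set $I_t$ of at most $w$ coordinates, $k\ge C\ell(w+\ell)$, and $\eta=C(\theta\ell+\ell^{3/2}/\sqrt k)$.
\end{itemize}
\end{prop}

\noindent\textit{Proof.}

\smallskip
\noindent\emph{Step 1: the noisy observation.} Let $S\subset\{1,\dots,n\}$ contain each index independently with probability $s\le1/2$, and put
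\[
\widehat H_t(x,S)=h_t(x)+\frac1{1-s}\sum_{i\notin S}f_{ti}(x_i).
\]
For fixed $x$, the difference $\widehat H_t-H_t$ is a sum of independent centered terms bounded by $\theta$, with total variance at most $2s$. By Bernstein's inequality, (A) holds whenever $\eta\ge C(\sqrt{s\ell}+\theta\ell)$.

To check (B), let $F_S(x)$ be the indicator of $\{\widehat H_t(x,S)\le b_t\text{ for all }t\}$, let $u=\E_SF_S$, and let $g=u-\Pi u$. The Hoeffding decomposition of $g$ has the form $g=\sum_{|A|>j}g_A$. Given $r\ge0$, let $Q_S$ be the orthogonal projection which keeps the components with $|A\cap S|\le r$. Then
\[
\E_S\|Q_Sg\|^2=\sum_A\Pp[|A\cap S|\le r]\,\|g_A\|^2\le\Pp[\mathrm{Bin}(j+1,s)\le r]\,\|g\|^2 .
\]
Moreover, $\|g\|^2=\E_S\langle F_S,g\rangle$ and $\langle F_S,g\rangle\le\|Q_Sg\|+\|F_S-Q_SF_S\|\,\|g\|$. Therefore
\begin{equation}\label{tail}
\|u-\Pi u\|\le\Pp[\mathrm{Bin}(j+1,s)\le r]^{1/2}+\E_S\|F_S-Q_SF_S\| .
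\end{equation}

\smallskip
\noindent\emph{Step 2: case (a).} Take $s=4\ell/k$ and $r=0$. The function $F_S$ does not depend on the coordinates in $S$, so the last term of \eqref{tail} vanishes. The first term is $(1-s)^{(j+1)/2}\le e^{-sk/4}=\eps$.

\smallskip
\noindent\emph{Step 3: case (b).} We use the following consequence of H\aa stad's switching lemma; see \cite{LMN} and \cite[Section 4.4]{OD}. If a function on a discrete cube is a product of $\{0,1\}$-valued functions, each depending on at most $w'$ variables, then its Fourier weight above degree $Cw'\log(2/\delta)$ is at most $\delta$.

Take $s=C_1\ell^2/k$ and $w'=2sw+4\ell$. Since $\E e^{|S\cap I_t|}\le e^{2sw}$, the probability that $|S\cap I_t|>w'$ for some $t$ is at most $me^{-4\ell}\le\eps/4$. Outside this event, once the coordinates outside $S$ are fixed, $F_S$ is a product of the kind just described. Thus $\|F_S-Q_SF_S\|\le\eps/4$ for $r=C_2w'\ell$, with $C_2$ absolute. The last term of \eqref{tail} is then at most $\eps/2$.

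Choose $C_1\ge32C_2$ large, and then choose the constant in $k\ge C\ell(w+\ell)$ large. This ensures that $s\le1/2$ and
\[
r=2C_2sw\ell+4C_2\ell^2\le sk/4\le s(j+1)/2 .
\]
By Chernoff's bound, the first term of \eqref{tail} is at most $e^{-sk/32}\le\eps/2$. In both cases, Proposition \ref{main} applies.\qed

\medskip

We also need a substitute for Nazarov's inequality. The next lemma is a variant of the Littlewood--Offord inequality for polytopes of O'Donnell, Servedio and Tan \cite{OST}, and its proof follows their idea of grouping coordinates at random. It uses Kane's theorem \cite{Kane}: for an intersection of $m$ half-spaces in $\{-1,1\}^B$ and a uniform point, the expected number of coordinates whose flip changes membership is at most $C\sqrt{B\log m}$.

\begin{lemma}\label{LO}
Let $v_1,\dots,v_m\in\R^n$ satisfy $\sum_i\min(v_{ti}^2,\theta^2)=1$ for all $t$. For all $b\in\R^m$ and $\lambda\ge2\theta$, the uniform measure on the cube satisfies
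\[
\mu\big(-\lambda<\max_t(v_t\cdot x-b_t)\le0\big)\le C\lambda\sqrt{\log m}.
\]
\end{lemma}

\noindent\textit{Proof.} Put $B=\lfloor1/(4\lambda^2)\rfloor$. We may assume that $B$ exceeds a large multiple of $\log m$. Place the coordinates independently and uniformly in $B$ groups. Fix $t$, give coordinate $i$ the mass $\min(v_{ti}^2,\theta^2)$, and call a group heavy if its mass is at least $1/(4B)$.

If fewer than $B/2$ groups are heavy, then some $\lceil B/2\rceil$ groups together carry less than a quarter of their expected mass. By Chernoff's bound and a union bound, this has probability at most $2^Be^{-1/(8\theta^2)}\le e^{-B}$, since $B\le1/(16\theta^2)$.

Call a group $I$ good for $t$ if $\sum_{i\in I}v_{ti}x_i\le-\lambda/2$. Given the groups, these events are independent under $\mu$. Since $\lambda/2\le1/(4\sqrt B)$, the Paley--Zygmund inequality shows that a heavy group is good with probability at least $3/32$. Thus, outside an event of probability $2me^{-cB}$, every $t$ has at least $B/50$ good groups.

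Let $\mathcal K=\{\max_t(v_t\cdot x-b_t)\le0\}$. If $x\in\mathcal K$ and $v_t\cdot x>b_t-\lambda$, then flipping all signs in a group which is good for $t$ takes $x$ out of $\mathcal K$. On the other hand, we can write $x_i=y_iz_{\text{group of }i}$, with $y$ and $z\in\{-1,1\}^B$ uniform and independent. Kane's theorem, applied to $z$, shows that the expected number of groups whose flip changes membership in $\mathcal K$ is at most $C\sqrt{B\log m}$. The probability in the statement is therefore at most $C\sqrt{(\log m)/B}+2me^{-cB}\le C\lambda\sqrt{\log m}$.\qed

\medskip
\noindent\textit{Proof of Theorem \ref{cube}.} Put $\ell=\log(mk)$. We may assume that $n>k$ and that $k$ exceeds a large multiple of $\ell^3$, as the claim is trivial otherwise. The measure $\nu$ is $(\lfloor k/2\rfloor,1)$-dominated by $\mu$. Let $w=\lfloor ck/\ell\rfloor$, with $c$ so small that the condition on the degree in Proposition \ref{prod}(b) holds for $\lfloor k/2\rfloor$, and let $\theta=w^{-1/2}$.

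Write $\mathcal K=\{M\le0\}$, where $M=\max_t(v_t\cdot x-b_t)$. A small perturbation, which does not change the trace of $\mathcal K$ on the cube, makes all $v_{ti}$ nonzero. Since $n>w$, we can rescale each constraint so that $\sum_i\min(v_{ti}^2,\theta^2)=1$. The set $I_t=\{i:|v_{ti}|>\theta\}$ then has at most $w$ elements, and $\sum_{i\notin I_t}v_{ti}x_i$ is a normalized sum with terms bounded by $\theta$. Apply Proposition \ref{prod}(b) after shifting the $b_t$. We obtain, for some $\lambda$ with $2\theta\le\lambda\le C\ell^{3/2}/\sqrt k$,
\[
\nu(M>0)\le\mu(M>-\lambda)+C/k,\qquad\nu(M\le0)\le\mu(M\le\lambda)+C/k .
\]
Two applications of Lemma \ref{LO} finish the proof.\qed

\section{Universality of the Sherrington--Kirkpatrick model with dependent media}\label{S5}

Let $J=(J_{ij})_{1\le i<j\le N}$ be a random medium, whose law may depend on $N$. For $\sigma\in\{-1,1\}^N$ and $\beta>0$, define the Hamiltonian and the free energy by
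\[
H^J(\sigma)=\frac1{\sqrt N}\sum_{i<j}J_{ij}\sigma_i\sigma_j,\qquad
F_N(J)=\frac1N\log\Big(2^{-N}\sum_\sigma e^{\beta H^J(\sigma)}\Big).
\]
When the couplings are independent and standard normal, $\E F_N(J)$ has a limit $p_{SK}(\beta)$ \cite{GT}, given by the Parisi formula \cite{Tal}. The limiting ground state energy is $e_{SK}=\lim_{\beta\to\infty}p_{SK}(\beta)/\beta$.

The same limits hold for independent non-Gaussian couplings \cite{CH,Cha}. They were extended in \cite{NPV} to media on Wiener space whose matrix $\Gamma$ is close to that of an independent medium. Recent formulas for orthogonally invariant media \cite{OAI} and for non-convex Gaussian models \cite{CHI} rely on an exact description of the whole law. In the next theorem, only a vanishing fraction of the $N(N-1)/2$ couplings needs to be examined at a time.

\begin{thm}\label{SK}
Let $k_N/N\to\infty$, and assume one of the following.
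\begin{itemize}
\item[(i)] The medium $J$ is $(k_N,\Lambda_N)$-dominated by the standard Gaussian medium, and $\log\Lambda_N=o(N)$.
\item[(ii)] Any $k_N$ of the couplings are independent, each coupling has mean zero and variance one, and $\tau(L):=\sup_{N,i,j}\E[J_{ij}^2\1_{\{|J_{ij}|>L\}}]$ tends to $0$ as $L\to\infty$.
\end{itemize}
Then, in probability, $F_N(J)\to p_{SK}(\beta)$ for every $\beta>0$, and $N^{-1}\max_\sigma H^J(\sigma)\to e_{SK}$.
\end{thm}

\begin{rem}
\begin{enumerate}
\item For identically distributed couplings with a fixed law, (ii) requires only two moments.
\item By Remark \ref{remdef}(ii), there are media with values $\pm1$ which satisfy (ii) and are generated by $O(N\log^2N)$ random bits.
\item Under (i), Corollary \ref{free} bounds the difference between $\E F_N(J)$ and its Gaussian value by $C\beta\big(\sqrt{N^{-1}\log\Lambda_N}+(N+\log k_N)/\sqrt{Nk_N}\big)$ for large $N$. That corollary applies equally to any model with $e^{O(N)}$ configurations and variances $O(N)$.
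\item Proposition \ref{sharp} shows that the condition $k_N/N\to\infty$ cannot be weakened for such general models. We do not prove that it is necessary for the Sherrington--Kirkpatrick model itself.
\end{enumerate}
\end{rem}

\noindent\textit{Proof of Theorem \ref{SK}.}

\smallskip
\noindent\emph{Step 1: reduction to a maximum.} We have $0\le N^{-1}\max H^J-F_N(J)/\beta\le(\log2)/\beta$, so the second assertion follows from the first. Fix $\beta$. Let $(g_\sigma)$ be independent standard Gumbel variables, independent of the media, and put
\[
M(J)=\max_\sigma\big(\beta H^J(\sigma)+g_\sigma\big),\qquad p=p_{SK}(\beta)+\log2 .
\]
By \eqref{gumbel}, it suffices to show that $M(J)/N\to p$ in probability. We shall apply our comparison results conditionally on $g$, with $m=2^N$ and $\ell=2N$, and then average over $g$.

\smallskip
\noindent\emph{Step 2: case (i).} Let $J^*$ be the standard Gaussian medium and let $\delta>0$. By Gaussian concentration and \eqref{gumbel}, the probability $\Pp[|M(J^*)/N-p|>\delta]$ is exponentially small in $N$. The vector $\beta H^J$ is $(k_N,\Lambda_N)$-dominated by $\beta H^{J^*}$, whose variances are at most $\beta^2N$. The shift in Theorem \ref{slep} is thus at most $C\beta N^{3/2}/\sqrt{k_N}=o(N)$. For large $N$, we get
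\[
\Pp\big[|M(J)/N-p|>2\delta\big]\le\Lambda_N\Big(\Pp\big[|M(J^*)/N-p|>\delta\big]+C2^Ne^{-2N}\Big)\longrightarrow0 .
\]

\smallskip
\noindent\emph{Step 3: truncation in case (ii).} Now let $J^*$ have independent entries with the same marginal laws as $J$. It is known that $M(J^*)/N\to p$ in probability \cite{Cha}. Indeed, replacing one entry by a Gaussian one changes $N\E F_N$ by at most a constant depending on $\beta$ times $\E\min(J_{ij}^2/N,|J_{ij}|^3/N^{3/2})+N^{-3/2}$, which is $o(1/N)$ uniformly in $i,j$. The Efron--Stein inequality gives $\mathrm{Var}\,F_N(J^*)\le\beta^2/N$.

Fix $L\ge1$ and let $N>L^2$. Write $J=J^{(1)}+J^{(2)}+J^{(3)}$, where the three terms are the centered versions of the parts of $J_{ij}$ on which $|J_{ij}|\le L$, $L<|J_{ij}|\le\sqrt N$ and $|J_{ij}|>\sqrt N$, respectively. Summing absolute values gives
\[
\E\max_\sigma|H^{J^{(3)}}(\sigma)|\le N\tau(\sqrt N)=o(N).
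\]
Next, $H^{J^{(2)}}(\sigma)$ is a sum of centered terms bounded by $2$, with total variance at most $N\tau(L)$. Choose $\lambda_L>0$ tending to infinity with $L$ and such that $\tau(L)e^{2\lambda_L}\le1$ for large $L$. If the terms are independent, Bennett's bound gives $\E\exp(\lambda_L|H^{J^{(2)}}(\sigma)|)\le2e^N$, and hence
\[
\E\big[H^{J^{(2)}}(\sigma)^{2N}\big]\le2e^N(2N)!\,\lambda_L^{-2N}.
\]
This moment involves at most $2N$ couplings at a time, so the bound remains valid under (ii) for large $N$. Summing over $\sigma$ and taking the $2N$-th root, we get $\E\max_\sigma|H^{J^{(2)}}(\sigma)|\le CN/\lambda_L$. Consequently
\begin{equation}\label{trunc}
\limsup_{N\to\infty}N^{-1}\,\E|M(J)-M(J^{(1)})|\le C\beta/\lambda_L ,
\end{equation}
and the same holds for $J^*$.

\smallskip
\noindent\emph{Step 4: conclusion.} Let $n=N(N-1)/2$. The law of $J$ is $(\lfloor k_N/2\rfloor,1)$-dominated by the product law of $J^*$. After division by $2L\sqrt{n/N}$, each $H^{J^{(1)}}(\sigma)$ is a normalized sum with terms bounded by $\theta=n^{-1/2}$. Proposition \ref{prod}(a) therefore compares both tails of $M(J^{(1)})$ with those of $M(J^{*(1)})$. The additive error is $C2^Ne^{-2N}$, and the shift is at most
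\[
C\beta L\sqrt N\Big(\frac N{\sqrt n}+\frac N{\sqrt{k_N}}\Big)=o(N).
\]
Combining this with \eqref{trunc}, Markov's inequality and the convergence of $M(J^*)/N$, we obtain for every $\delta>0$
\[
\limsup_{N\to\infty}\Pp\big[|M(J)/N-p|>4\delta\big]\le\frac{C\beta}{\delta\lambda_L}.
\]
Letting $L\to\infty$ finishes the proof.\qed

\end{document}
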